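# From two cards to the whole deck: products of separable permutations, riffle shuffles, and Oliveira's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a product of $C\log n$ independent uniform separable permutations of size $n$ is close to uniform in total variation. This order is optimal. The proof rests on a general theorem: under two local conditions, a shuffle containing random switches mixes the whole deck within a constant factor of $\log n$ plus the time it takes to mix two cards. The same theorem gives the optimal order $\log n$ for the Thorp shuffle on every even number of cards, and for the clumpy and dealer riffle shuffles. A related argument proves Oliveira's conjecture that the interchange process on any weighted graph with spectral gap $\gamma$ mixes in time $O(\gamma^{-1}\log n)$.

## 1. Results

Let $\sigma_1,\sigma_2,\dots$ be independent copies of a random permutation $\sigma\in\mathfrak S_n$, and put $\Sigma_t=\sigma_t\cdots\sigma_1$. Card $x$ is at position $\Sigma_tx$ at time $t$. Let $d(t)$ be the total variation distance of $\Sigma_t$ from uniform, and let $t_{\rm mix}$ be the first time at which $d(t)\le 1/4$. Let $d_2(t)$ be the maximum over $x\ne y$ of the distance of $(\Sigma_tx,\Sigma_ty)$ from a uniform pair of distinct positions. The letters $c,C$ denote positive constants that may change from line to line.

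### Separable permutations

A permutation is *separable* if it avoids 2413 and 3142. Uniform separable permutations converge to the Brownian separable permuton [2].

Gorski [5] showed that a product of $k$ independent uniform separable permutations converges to the composition $P_1\cdots P_k$ of independent Brownian separable permutons. He proved that the *mean* $\mathbb E[P_1\cdots P_k]$ tends to the uniform permuton, and asked whether $P_1\cdots P_k$ itself does. That would mean that pattern densities cannot distinguish a long product from a uniform permutation. We show that no statistic can, and we determine the order of the number of factors needed.

**Theorem 1.** *Let $\sigma$ be a uniform separable permutation of size $n$.*

1. *For large $n$, we have $d(t)\le 1/n$ whenever $t\ge C\log n$. For fixed $\varepsilon>0$, we have $d(t)\to1$ if $t\le(1-\varepsilon)\log n/\log(3+2\sqrt2)$.*
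2. *Almost surely, $P_1\cdots P_k$ converges to the uniform permuton as $k\to\infty$.*

### A two-card criterion

A *switch shuffle* has the form $\sigma=\pi\xi$. Here $\pi$ is a permutation and $M$ is a partial matching of $[n]$, with any joint law. Given $(\pi,M)$, the permutation $\xi$ swaps each pair of $M$ according to an independent fair coin. Cards $x,y$ *meet* at step $t$ if $\{\Sigma_{t-1}x,\Sigma_{t-1}y\}\in M_t$.

These are the Monte shuffles of Morris [11]. His mixing criterion also involves only pairs of cards, but it loses powers of $\log n$.

**Theorem 2.** *For $a\in(0,1)$ and $A\ge1$ there is $C$ with the following property. Suppose that a switch shuffle on $n\ge C$ cards satisfies:*

* **(a)** *each position is covered by $M$ with probability at least $a$;*
* **(b)** *any two given cards meet at step $t$ with probability at most $Ae^{-at}$, for $1\le t\le a\log n$;*
* **(c)** *$d_2(t_2)\le n^{-a}$.*

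*Then $d(t)\le1/n$ for all $t\ge C(t_2+\log n)$.*

### Riffle shuffles

**Theorem 3.** *The Thorp shuffle on any even number $n$ of cards has $t_{\rm mix}=\Theta(\log n)$. So does the Markovian (clumpy or dealer) riffle shuffle with any fixed parameter $p\in(0,1)$.*

The models are defined in Section 5. The best previous bounds known to us are $O(\log^4n)$, due to Morris [11] for the Thorp shuffle and to Jonasson and Morris [8] for the Markovian shuffle. For $n$ a power of two, the optimal order for the Thorp shuffle was recently proved in [13]. That proof uses the hypercube structure and leaves general even $n$ open.

### The interchange process

On a connected weighted graph with $n\ge2$ vertices, let the cards at $u$ and $v$ swap at rate $w_{uv}$. Let $\gamma$ be the spectral gap of the motion of one card.

**Theorem 4 (Oliveira's conjecture).** *There is an absolute constant $C$ such that $t_{\rm mix}\le C\gamma^{-1}\log n$.*

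For the conjecture, see [12, Section 10], [7, Conjecture 1] and [1, Conjecture 1.6]. The best previous general bound is $O(\gamma^{-1}\log^2n)$, derived by Alon [1] from a method of Hermon, Kozma and Salez. Alon also proved the conjectured bound for unlabelled particles.

We do not obtain sharp constants or cutoff, and we do not treat biased Brownian separable permutons.

### Method and credit

We reveal the paths of some cards and follow the conditional law of one more. This idea comes from Morris [10] and from Hoang, Morris and Rogaway [6]. Revealing cards in random order is used in [13], and by Defant [4], who combines it with an auxiliary replica process on the cycle. The passage from a large fraction of the cards to the whole deck is due to [13, 14]. Section 2 reproves it in the form we need.

The new steps are the contraction of the conditional law from two-card information alone (Section 3), a uniform two-card spectral gap for separable permutations (Section 4), and a spectral gap for the replica process on an arbitrary graph (Section 6).

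## 2. From one hidden card to the whole deck

Independently of $\sigma$, choose a uniform $m$-set $S\subseteq[n]$ of *hidden* cards and a uniform $x\in S$. Let $p$ be the conditional law of $\sigma x$ given $S$, $x$ and $\sigma|_{S^c}$. Put
$$\chi_m=\mathbb E\Big[m\sum_up(u)^2-1\Big]=m\,\mathbb E\sum_{u\in\sigma S}\Big(p(u)-\frac1m\Big)^2,\qquad \chi=\sum_{m\ge n/5}\chi_m .$$
By Jensen's inequality, conditioning on more information can only increase $\chi_m$.

**Proposition 5** (after [13, 14]). *For large $n$ and every random $\sigma\in\mathfrak S_n$,*
$$d(16)\le C\big(\sqrt\chi+|\mathbb E\operatorname{sgn}\sigma|+n^{-3/2}\big).$$

*Proof.* In this proof, norms, convolutions and Fourier transforms of functions are taken with respect to uniform probability measures. Let $f$ be the density of $\sigma$.

Take a uniformly random partition of $[n]$ into four parts $B_i$ of nearly equal size, and let $H_i=\mathrm{Sym}(B_i)$. Let $f_i$ be the average of $f$ over the cosets $\sigma H_i$. It is the density of $\sigma|_{B_i^c}$.

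Reveal the cards of $B_i^c$ in random order. Relative entropy is at most chi-square divergence, so by the chain rule the expected relative entropy of $f_i$ is at most $\chi$. By Pinsker's inequality we can fix a partition with
$$\eta:=\sum_i\|f_i-1\|_1\le4\sqrt{2\chi}.$$
Put $g=f\,\mathbf 1\{\max_if_i\le2\}$. Then $\|f-g\|_1\le\sum_i\|f_i\mathbf 1_{f_i>2}\|_1\le2\eta$, and $g$ has average at most 2 on every coset $\sigma H_i$.

Let $\lambda$ be an irreducible unitary representation of $\mathfrak S_n$, of dimension $d_\lambda$. Let $\nu$ be an irreducible representation of $H_i$, with character $\psi_\nu$. Let $E_{i,\nu}$ be the projection onto the $\nu$-isotypic part of $\lambda$. Then $\hat g(\lambda)E_{i,\nu}$ is the Fourier transform of
$$\sigma\longmapsto \frac{d_\nu}{|H_i|}\sum_{h\in H_i}g(\sigma h^{-1})\psi_\nu(h).$$
Since $\|\psi_\nu\|_2=1$, Young's inequality on each coset bounds the $L^2$ norm of this function by $2d_\nu$. By Plancherel's formula,
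$$d_\lambda\|\hat g(\lambda)E_{i,\nu}\|_{HS}^2\le4d_\nu^2.$$

Every constituent $\nu_1\otimes\dots\otimes\nu_4$ of the restriction of $\lambda$ to $H_1\times\dots\times H_4$ has a factor of dimension at most $d_\lambda^{1/4}$. Hence the sum of the projections $E_{i,\nu}$ with $d_\nu\le d_\lambda^{1/4}$ dominates the identity.

Liebeck and Shalev [9, Theorem 2.6] proved that $\sum_\lambda d_\lambda^{-s}=2+O(n^{-s})$ for each fixed $s>0$. Applying this to $H_i$ with $s=1$ gives $\sum_{d_\nu\le D}d_\nu^2\le CD^3$. Therefore $\|\hat g(\lambda)\|_{HS}^2\le Cd_\lambda^{-1/4}$, and
$$\sum_{d_\lambda>1}d_\lambda\|\hat g(\lambda)^{16}\|_{HS}^2\le C\sum_{d_\lambda>1}d_\lambda^{-3}\le Cn^{-3}.$$
The trivial and sign coefficients of $g$ are within $2\eta$ of $1$ and $\mathbb E\operatorname{sgn}\sigma$, respectively. Plancherel's formula now gives
$$\|g^{*16}-1\|_2\le C(\eta+|\mathbb E\operatorname{sgn}\sigma|+n^{-3/2}).$$
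Finally, $\|f^{*16}-g^{*16}\|_1\le32\eta$. ∎

From now on, vector norms are Euclidean and matrix norms are operator norms.

## 3. Proof of Theorem 2

Constants in this section depend only on $a$ and $A$.

### 3.1 Rounds and the shadow walk

Put $b=a/40$. Choose $\varepsilon>0$ with $3\varepsilon^{b/2}\le1/2$, and an integer $L$ with $Ae^{-aL}\le\varepsilon$.

A *round* consists of $L$ steps, where only the switches of the last step are regarded as switches. A round is again a switch shuffle, because
$$\pi\xi\Sigma_{L-1}=(\pi\Sigma_{L-1})(\Sigma_{L-1}^{-1}\xi\Sigma_{L-1}).$$
It satisfies (a). We now count time in rounds, and put $T=\lfloor\min(a/L,1/12)\log n\rfloor$. Then $4^T\le n^{1/8}$, and (b) gives
$$\mathbb P(\text{two given cards meet in round }t)\le\varepsilon^t\qquad(1\le t\le T).\tag{1}$$

Fix a hidden set $S$. An *observer* sees every $(\pi_t,M_t)$, and the coin of every switch entered by a card outside $S$. This information $\mathcal O$ determines the paths of the cards outside $S$. Those paths do not depend on the unobserved coins. So, given $\mathcal O$, the unobserved coins are independent and fair.

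Flip each unobserved coin independently with probability $1/2$, and call the resulting process $\Sigma'_t$. Given $\mathcal O$, it is an independent copy of $\Sigma_t$.

For $x\in S$, the *shadow walk* is $w_t=\Sigma_t^{-1}\Sigma_t'x$. It starts at $x$ and moves on the set of cards. If card $w_{t-1}$ meets a hidden card in round $t$ of the original process, the walk moves to that card with probability $1/2$. Otherwise it stays put.

Let $B_S(x,y)=\mathbb P(w_T=y)=\mathbb P(\Sigma_T'x=\Sigma_Ty)$. This matrix is symmetric. Let permutations act on vectors by moving coordinates. For $f$ supported on $S$,
$$\mathbb E\,\big\|\mathbb E[\Sigma_Tf\mid\mathcal O]\big\|^2=\mathbb E\langle\Sigma_Tf,\Sigma'_Tf\rangle=\langle f,B_Sf\rangle.\tag{2}$$

### 3.2 The shadow escapes

**Lemma 6.** *Let $S$ contain $x$, and contain each other card independently with probability $\theta\ge1/5$. Then $\mathbb E B_S(x,x)\le Ce^{-cT}$.*

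*Proof.* There are at most $3^T$ families of disjoint intervals in $\{1,\dots,T\}$. We use this twice.

*Step 1: $x$ meets many hidden cards.* By (a), card $x$ has at least $aT/2$ meetings, except with probability $e^{-cT}$.

Call round $t$ a *repeat* if $x$ meets a card that it already met in a round $s<t$. Attach to the repeat the interval $(s,t]$. Any finite family of intervals has a disjoint subfamily covering at least half its union: take alternate members of a minimal subcover. So $aT/4$ repeats yield disjoint attached intervals of total length at least $aT/8$.

Fix a disjoint family of intervals $(s_i,t_i]$. By (1) and the Markov property at the times $s_i$, the probability that $x$ meets the same card in rounds $s_i$ and $t_i$, for every $i$, is at most $\varepsilon^{\sum(t_i-s_i)}$. Thus the probability of at least $aT/4$ repeats is at most $3^T\varepsilon^{aT/8}\le2^{-T}$.

Outside these events, $x$ meets at least $aT/4$ distinct cards. The original process is independent of $S$. Hence at least $bT$ of these cards are hidden, except with probability $e^{-cT}$.

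*Step 2: returns are unlikely.* Suppose that the shadow leaves $x$ in round $s$. While it is away, the positions $\Sigma_tx$ and $\Sigma_t'x$ are distinct. They move exactly like two cards, except when they enter the same switch. In that case they merge with probability $1/2$, and each non-merging outcome has probability $1/4$ instead of $1/2$.

So until they merge, their transition probabilities are dominated by those of two cards. By (1), given the history through round $s$, the probability that the shadow first returns in round $t$ is at most $\varepsilon^{t-s}$. As in Step 1, the completed excursions $(s,t]$ have total length at least $bT/2$ with probability at most $3^T\varepsilon^{bT/2}\le2^{-T}$.

Call round $t$ an *opportunity* if $w_{t-1}=x$ and $x$ meets a hidden card. At each opportunity, the shadow leaves and stays away through time $T$ with conditional probability at least $\frac12(1-\sum_{j\ge1}\varepsilon^j)\ge\frac14$. So the probability of at least $bT/2$ opportunities is at most $(3/4)^{bT/2-1}$.

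If $w_T=x$, every round in which $x$ meets a hidden card is an opportunity or lies in a completed excursion. Together with Step 1, this proves the lemma. ∎

### 3.3 Polynomial contraction

Let $\Pi$ be a product of $k t_2$ original steps, where $k=\lceil6/a\rceil$. The standard inequality $d_2(kt_2)\le(2d_2(t_2))^k$ gives $d_2(kt_2)\le n^{-3}$. Hence, for $x\neq y$ and $u\ne v$,
$$\big|n(n-1)\,\mathbb P(\Pi x=u,\Pi y=v)-1\big|\le 1/n.\tag{3}$$

A *block* consists of $\Pi$, which the observer sees entirely, followed by $T$ rounds. For all $x,y\in[n]$ define
$$F_S(x,y)=\mathbb E\,B_{\Pi(S\cup\{x,y\})}(\Pi x,\Pi y).$$
This is a symmetric $n\times n$ matrix. By (2), if $f$ is supported on $S$, the conditional expectation of its image after one block has mean squared norm $\langle f,F_Sf\rangle$.

The vector to be contracted will depend on $S$. We therefore need a bound that holds for all vectors at once.

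**Lemma 7.** *There is $c>0$ such that, for every $m\ge n/5$, all but a fraction $n^{-10}$ of the $m$-sets $S$ satisfy $\langle f,F_Sf\rangle\le n^{-c}\|f\|^2$ for every $f$ with sum zero.*

*Proof.* First let $S$ contain each card independently with probability $m/n$.

Given the original process over $T$ rounds, let $R(u)$ be the set of cards that the shadow from $u$ can reach when all cards are hidden. Then $|R(u)|\le2^T$. For any hidden set, the shadow from $u$ stays in $R(u)$, and its conditional law depends only on which cards of $R(u)$ are hidden.

*The mean.* Put $\beta(u,v)=\mathbb E_SB_{S\cup\{u,v\}}(u,v)$. Since $\beta(u,v)\le\mathbb P(v\in R(u))$, its average $\bar\beta$ over $u\ne v$ is at most $2^T/(n-1)$.

The law of $S$ is invariant under permutations, so $\mathbb E_SF_S(x,y)=\mathbb E\beta(\Pi x,\Pi y)$. By (3), this is within $\bar\beta/n$ of $\bar\beta$ when $x\ne y$. By Lemma 6, it is at most $Ce^{-cT}$ when $x=y$. The norm of a symmetric matrix is at most its largest absolute row sum. So, with $\mathbf J$ the all-ones matrix,
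$$\|\mathbb E_SF_S-\bar\beta\mathbf J\|\le Ce^{-cT}+2\bar\beta.\tag{4}$$

*The fluctuation.* Change whether one card $z$ belongs to $S$, and let $\Delta$ be the resulting change in $F_S$. Row and column $z$ of $\Delta$ vanish. The other entries satisfy
$$|\Delta(x,y)|\le\mathbb P\big(\Pi y,\Pi z\in R(\Pi x)\big).$$
For $x\ne z$, (3) therefore gives
$$\sum_y|\Delta(x,y)|\le2^T\,\mathbb P\big(\Pi z\in R(\Pi x)\big)\le\frac{(1+1/n)4^T}{n-1}\le2n^{-7/8}.$$
Hence $\|\Delta\|\le2n^{-7/8}$.

We use the matrix bounded differences inequality [15, Corollary 7.5]. It applies to a symmetric $n\times n$ matrix $F$ that depends on $n$ independent variables and changes by at most $h$ in norm when one variable changes. It states that
$$\mathbb P\big(\lambda_{\max}(F-\mathbb EF)\ge s\big)\le n\exp\big(-s^2/(8nh^2)\big).$$
With $s=n^{-1/4}$ and $h=2n^{-7/8}$, the right side is $n\exp(-n^{1/4}/32)$. Conditioning on $|S|=m$, the mode of $|S|$, costs a factor of at most $n+1$. Combine this with (4), using $\mathbf Jf=0$. ∎

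### 3.4 Conclusion

Choose $(S,x)$ as in Section 2 and run independent blocks. After $j$ blocks, let $S_j$ be the set of positions of the hidden cards. Let $p_j$ be the observer's conditional law for the position of $x$, and put $f_j=p_j-\mathbf 1_{S_j}/m$. This vector is supported on $S_j$, has sum zero, and has norm at most 1.

The next block is independent of $(S_j,f_j)$, and $f_{j+1}$ is the conditional expectation of the image of $f_j$. Also $S_j$ is a uniform $m$-set, because $S$ is uniform and independent of the shuffle. Lemma 7 gives
$$\mathbb E\|f_{j+1}\|^2=\mathbb E\langle f_j,F_{S_j}f_j\rangle\le n^{-c}\,\mathbb E\|f_j\|^2+n^{-10}.$$
For a sufficiently large constant $j$, we get $\mathbb E\|f_j\|^2\le n^{-6}$. The product of $j$ blocks then has $\chi\le n^{-4}$.

Given all the $(\pi_t,M_t)$ and the copies of $\Pi$, the sign of this product has mean zero as soon as there is one switch. Its mean is therefore at most $(1-a)^{jT}$ in absolute value, which is at most $n^{-2}$ for a large constant $j$. By Proposition 5, the distance after $16j$ blocks is at most $Cn^{-3/2}\le1/n$. A block has $O(t_2+\log n)$ steps. ∎

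## 4. Separable permutations

We use the following standard facts (see [2]). The separable class is closed under inverse, reverse, complement and substitution. Its elements of size $k$ correspond bijectively to plane trees with $k$ leaves in which every internal node has at least two children and a sign, with signs alternating along branches. A node $\oplus$ denotes a direct sum and a node $\ominus$ a skew sum.

Let $s_k$ be the number of separable permutations of size $k$, with $s_0=1$. Let $K$ be the two-card transition matrix. It is symmetric, by closure under inverse. Our main task is to prove that $K$ has a spectral gap independent of $n$.

### 4.1 A cyclic symmetry

Put $N=n+1$, and extend each permutation to $\mathbb Z_N$ by $\sigma(0)=0$.

**Lemma 8.** *For each $x$, the map $\sigma\mapsto\sigma(x+\cdot)-\sigma(x)$ is a bijection of the separable permutations of size $n$.*

*Proof.* Call five points a *pentagram* if $\sigma$ acts on their cyclic order by $i\mapsto\pm2i+\text{const}\pmod5$. An occurrence of 2413 or 3142 is the same thing as a pentagram through $0$. A pentagram avoiding $0$ has pattern 13524, 24135, 35241, 41352 or 52413, or the reverse of one of these. Each contains 2413 or 3142.

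So $\sigma$ is separable exactly when it has no pentagram. This property is invariant under rotations of positions and of values. The inverse map uses $-x$ in place of $x$. ∎

### 4.2 Counting estimates

The generating function of the unsigned trees satisfies $Y=z+Y^2/(1-Y)$. Equivalently, $Y=z\phi(Y)$ with $\phi(w)=(1-w)/(1-2w)$. Put $\tau=1-2^{-1/2}$ and $\rho=\tau/\phi(\tau)=3-2\sqrt2$.

Let $\eta_i$ be independent variables with generating function $\phi(\tau w)/\phi(\tau)$. They are aperiodic, with mean 1 and finite variance. Lagrange inversion and the local central limit theorem give
$$\rho^m\tau^{-j}[z^m]Y^j=\frac jm\,\mathbb P(\eta_1+\dots+\eta_m=m-j)\asymp jm^{-3/2}\tag{5}$$
for large $m$, uniformly over $1\le j\le C\sqrt m$, for each fixed $C$. In particular, $s_k\asymp\rho^{-k}(k+1)^{-3/2}$.

A permutation of size $k$ with a marked point $(x,u)$ has *type* $(x,\bar x;u,\bar u)$, where $\bar x=k+1-x$ and $\bar u=k+1-u$. Every type is realized by a cyclic shift, which is separable.

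**Lemma 9.** *Fix $Q\ge1$. If $x/u$ and $\bar x/\bar u$ lie in $[1/Q,Q]$, then at least*
$$c_Q\,\frac{\rho^{-k}k^{-3/2}}{\min(x,\bar x)}$$
*separable permutations of size $k$ send $x$ to $u$.*

*Proof.* By rotating the diagram, assume that $x\le\bar x$. If $x$ is bounded, take the direct sum of a suitable cyclic shift of size $\max(x,u)$ with an arbitrary separable permutation.

Now let $x$ be large. For each integer $p\in[x/(4Q),x/(2Q)]$, prescribe the numbers of points southwest, northwest, southeast and northeast of the mark to be
$$q=\big(\min(x,u)-1-p,\ \ (x-u)_++p,\ \ (u-x)_++p,\ \ \min(\bar x,\bar u)-1-p\big).$$
This places the mark at $(x,u)$. The first three entries are $\asymp x$ and the fourth is $\asymp k$.

Count the trees whose root is $\oplus$ and whose marked leaf has $2h$ ancestors, where $\sqrt x\le h\le2\sqrt x$. Each ancestor has $l$ subtrees to the left of the marked branch and $r$ to the right, with $(l,r)\ne(0,0)$. At a $\oplus$ node these lie southwest and northeast of the mark. At a $\ominus$ node they lie northwest and southeast. All their signs are forced.

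The weights $\tau^{l+r}$ sum to $(1-\tau)^{-2}-1=1$. Sample the $2h$ pairs $(l,r)$ independently with these weights, and let $J_i$ be the total number of subtrees in quadrant $i$. The number of trees, multiplied by $\rho^{k-1}$, equals
$$\mathbb E\prod_{i=1}^4\rho^{q_i}\tau^{-J_i}[z^{q_i}]Y^{J_i}.$$
By the law of large numbers, all $J_i\asymp\sqrt x$ with probability at least $1/2$. By (5), the expectation is at least $cx^{-3}x^{1/2}k^{-3/2}$. Now sum over the $\asymp x^{3/2}$ choices of $(p,h)$. ∎

For a two-card state $z=(x,y)$, the points $0,x,y$ cut $\mathbb Z_N$ into three arcs. Let $g_1,g_2,g_3$ be the lengths of the arcs with ends $\{0,x\}$, $\{x,y\}$ and $\{y,0\}$. Define $g_i'$ in the same way for $z'=(u,v)$.

**Lemma 10.** *If every $g_i'/g_i$ lies in $[1/32,32]$, then $K(z,z')\ge cN/(g_1g_2g_3)$.*

*Proof.* Reverse and complement give $K(z,z')=K(-z,z')=K(z,-z')$. So $K$ depends only on $(g,g')$. Exchanging the two cards and applying Lemma 8 shows that $K$ is invariant under simultaneous permutations of the three indices. Since $K$ is also symmetric, we may assume that $x<y$, that $u<v$, and that $r:=g_2$ is the smallest of the six lengths. We must show that
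$$K(z,z')\ge \frac{c}{r\min(g_1,g_3)}.$$

Since $g_2'-g_2=(g_1-g_1')+(g_3-g_3')$, we can choose integers $0\le\Delta_i\le(g_i-g_i')_+$ with $\Delta_1+\Delta_3=g_2'-g_2$. Take marked separable permutations of the following types:
$$\begin{aligned}
\alpha&:\ (\Delta_1+p_1,\ p_2;\ \ p_1+p_4,\ \Delta_1+p_2-p_4),\\
\beta&:\ (r+1-p_2,\ \Delta_3+p_3;\ \ r+1+\Delta_3-p_2+p_4,\ p_3-p_4),\\
\zeta&:\ (g_1+1-\Delta_1-p_1,\ g_3+1-\Delta_3-p_3;\ \ g_1'+1-p_1-p_4,\ g_3'+1-p_3+p_4).
\end{aligned}$$
Substitute $\alpha\oplus\beta$ for the marked point of $\zeta$. The result is a separable permutation of size $n$. The marks of $\alpha$ and $\beta$ land at $(x,u)$ and $(y,v)$.

If $r$ is bounded, take $p=(1,1,1,0)$, fix $\alpha$ and $\beta$, and apply Lemma 9 to $\zeta$.

If $r$ is large, let $p_1,p_2,p_3$ range over the integers in $[r/5,r/4]$, and $p_4$ over those in $[0,r/10]$. All entries in the types of $\alpha$ and $\beta$ are then $\asymp r$. The entries for $\zeta$ are comparable to $(g_1,g_3;g_1,g_3)$.

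Require $\alpha=\alpha'\ominus1$ and $\beta=\beta'\ominus1$, with the marks in $\alpha'$ and $\beta'$. The construction is then injective. Indeed, in the resulting tree, $\alpha$ and $\beta$ are the two branches containing the marks at the last common ancestor of those marks. They determine $p$ and $\zeta$.

Applying Lemma 9 to $\alpha',\beta',\zeta$ gives at least
$$c\,r^4\,(r^{-5/2})^2\,\frac{\rho^{-n}n^{-3/2}}{\min(g_1,g_3)}$$
permutations. Divide by $s_n$. ∎

### 4.3 The two-card gap

**Lemma 11.** *There is an absolute $\lambda<1$ such that, for large $n$, the norm of $K$ on vectors with sum zero is at most $\lambda$.*

*Proof.* Choose $J$ with $N/16<2^J\le N/8$. Partition the states into boxes $D_j$ according to $j_i=\min(\lfloor\log_2g_i\rfloor,J)$. The index $j$ ranges over the elements of $\{0,\dots,J\}^3$ with some coordinate equal to $J$. Choosing the two arcs other than one with $j_i=J$ shows that $|D_j|\asymp v_j/N$, where $v_j=2^{j_1+j_2+j_3}$.

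Put $j^+_i=\min(j_i+1,J)$. Lemma 10 gives
$$K(z,z')\ge c/|D_j|\qquad(z\in D_j,\ z'\in D_j\cup D_{j^+}).\tag{6}$$
For a vector $F$, let $m_j$ be its mean on $D_j$, and put $\delta_j=m_j-m_{j^+}$. By (6) and Jensen's inequality,
$$\langle F,(I-K)F\rangle\ge c\sum_j\sum_{z\in D_j}(F(z)-m_j)^2+c\sum_j|D_j|\delta_j^2.\tag{7}$$

Write $*=(J,J,J)$, and let $j^{(k)}$ be the $k$th iterate of $j\mapsto j^+$. By Cauchy–Schwarz,
$$(m_j-m_*)^2\le3\sum_{k\ge0}(3/2)^k\delta_{j^{(k)}}^2.$$
If $j^{(k)}=i\ne*$, then a fixed coordinate of $i$ that is smaller than $J$ has increased by exactly $k$. Summing geometric series in the other two coordinates gives $\sum_{j:\,j^{(k)}=i}v_j\le4\cdot2^{-k}v_i$. Since $\delta_*=0$, we obtain
$$\sum_jv_j(m_j-m_*)^2\le48\sum_iv_i\delta_i^2.$$
Together with (7), this gives $\langle F,(I-K)F\rangle\ge c\|F-m_*\|^2$. The right side is at least $c\|F\|^2$ when $F$ has sum zero.

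For the negative spectrum, apply (6) within each box:
$$\langle F,(I+K)F\rangle=\tfrac12\sum_{z,z'} K(z,z')(F(z)+F(z'))^2\ge c\|F\|^2.\qquad∎$$

### 4.4 Proof of Theorem 1

*Part 1.* Let $\pi$ be uniform separable, and choose a parity independently and uniformly. Let $M$ consist of the pairs $\{i,i+1\}$ with $i$ of that parity and $|\pi(i)-\pi(i+1)|=1$. Swapping such a pair preserves both separability and $M$. So $\pi\xi$ is uniform separable.

Exactly $2s_{n-1}$ separable permutations have consecutive values at two given adjacent positions. Each position is therefore covered with probability at least $s_{n-1}/s_n\ge c$. This is (a).

By Lemma 8, $\sigma(y)-\sigma(x)$ has the law of $\sigma(y-x)$ in $\mathbb Z_N$. So the difference between the positions of two cards evolves as the one-card chain. That chain is symmetric and is a factor of $K$. By Lemma 11, its $t$-step transition probabilities are at most $1/n+\lambda^t$. Two cards can meet only when their difference is $\pm1$, and (b) follows.

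Lemma 11 also gives $d_2(t)\le n\lambda^t$, so (c) holds with $t_2=O(\log n)$. Theorem 2 gives the upper bound.

For the lower bound, $\Sigma_t$ takes at most $s_n^t$ values, which is $o(n!)$ in the stated range.

*Part 2.* Let $f,g:[0,1]\to[-1,1]$ be continuous, with $\int g=0$. Let $f_n,g_n$ be their averages over the $n$ intervals of length $1/n$. The integral of $f\otimes g$ against the permuton of $\Sigma_k$ is
$$I_n=\frac1n\sum_xf_n(x)g_n(\Sigma_kx).$$
The mean of $g_n\otimes g_n$ over distinct pairs is $O(1/n)$. By Lemma 11,
$$\mathbb EI_n^2=n^{-2}\langle f_n\otimes f_n,K^k(g_n\otimes g_n)\rangle+O(1/n)\le\lambda^k+O(1/n).$$
For fixed $k$, the permuton of $\Sigma_k$ converges in distribution to $P_1\cdots P_k$ [5, Theorem 1.3]. Hence
$$\mathbb E\Big(\int f\otimes g\;d(P_1\cdots P_k)\Big)^2\le\lambda^k.$$
This is summable in $k$, so the integrals tend to zero almost surely. Now use a countable dense family of pairs $(f,g)$, the uniform marginals, and the Stone–Weierstrass theorem. ∎

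## 5. Proof of Theorem 3

Both shuffles have at most $2^n$ outcomes per step, which gives the lower bounds. For the upper bounds we verify (a)–(c) with $t_2=O(\log n)$.

### 5.1 The Thorp shuffle

For $0\le x<n/2$, the cards at $x$ and $x+n/2$ go to $2x$ and $2x+1$ in a uniformly random order, independently for different $x$. This is a switch shuffle covering every position. A card at $x$ moves to $2x+\text{(a fair bit)}\pmod n$. The bits of two cards are independent unless the cards meet.

Put $\ell=\lfloor\log_2n\rfloor-2$. Just after a meeting, two cards are at cyclic distance 1. After $j$ more steps their distance is less than $2^{j+1}$. So they meet at most once in the first $\ell$ steps.

Until their first meeting they move as independent walks. For $t\le\ell$, such a walk takes any given value at time $t-1$ with probability at most $2^{1-t}$. The probability of meeting at step $t\le\ell$ is therefore at most $2^{1-t}$, which gives (b).

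By the Markov property, the meeting probability at each step after $\ell$ is $O(1/n)$. So from time $\ell$ to time $3\ell$ the cards can be coupled with independent walks, with failure probability $O(\ell/n)$. In $2\ell$ steps, such a walk moves from $x$ to $4^\ell x$ plus a uniform integer in $[0,4^\ell)$. Modulo $n$, this is within $O(1/n)$ of uniform. Hence $d_2(3\ell)=O(\ell/n)$. ∎

### 5.2 The Markovian riffle shuffle

It suffices to treat the inverse shuffle, which has the same $d(t)$. Label the positions by a stationary Markov chain $\omega_1,\dots,\omega_n$ on $\{0,1\}$ that changes state with probability $p$. Move the cards labelled 0 to the top, preserving relative orders. Thus
$$\sigma x=\begin{cases}\#\{i\le x:\omega_i=0\}&\text{if }\omega_x=0,\\ x+\#\{i>x:\omega_i=0\}&\text{if }\omega_x=1.\end{cases}\tag{8}$$
The clumpy shuffle has $p<1/2$ and the dealer shuffle has $p>1/2$. Constants here depend on $p$.

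*Condition (a).* Choose a uniform residue modulo 3, and consider the pairs $\{i,i+1\}$ with $i$ in that class. Given all labels outside these pairs, the pairs are independent. Each of the four labellings of a pair has probability at least $c$. So we may generate each pair, with probability $2c$, by a fair choice between 01 and 10. Put those pairs in $M$. Changing the choice multiplies $\sigma$ on the right by $(i\ i+1)$. This gives a switch shuffle satisfying (a).

*Cells.* The labels can also be generated as follows. Site 1 starts a *cell*, and each later site starts a new cell independently with probability $1-|1-2p|$. Each cell starts with an independent fair bit. Within a cell the labels are constant if $p\le1/2$, and alternating otherwise.

Put $\Lambda=\log^2n$. By geometric tails and Hoeffding's inequality, the following hold at a given step except with probability $O(n^{-10})$:

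* all cells have length at most $\Lambda$;
* the number of zeros in every interval $I$ is within $\Lambda^2\sqrt{|I|}$ of $|I|/2$;
* every interval of length at least $\sqrt n/3$ contains at least $c\sqrt n$ one-site cells.

We use only $O(\log n)$ steps, so the exceptions add $O(n^{-9})$ to the bounds below. We suppress this term.

*Condition (b).* Let $b_x$ be the integer whose binary digits, starting with the lowest, are the labels of card $x$ in steps $1,\dots,t$. Iterating (8) gives
$$\Sigma_tx=2^{-t}(x+nb_x)+O(n^{0.6}).$$
Let $t\le t_0=\lfloor0.1\log_2n\rfloor$. Then $|\Sigma_tx-\Sigma_ty|\le\sqrt n$ forces $b_x-b_y$ to equal one particular integer. Given the earlier labels, this prescribes at each step whether the two labels agree. So the event has probability at most $\max(p,1-p)^t$. This gives (b).

Similarly, $\Sigma_tx$ is within $\sqrt n$ of $0$ or $n$ with probability at most $2^{1-t}$. Call a pair $(x,y)$ *separated* if $0,x,y,n$ are mutually more than $\sqrt n$ apart. By the Markov property, at each time $t\ge t_0$ the two cards are separated except with probability $n^{-c}$.

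*Condition (c).* Run two copies of the two-card chain to time $t_0$. While their states $(x,y)$ and $(x',y')$ are both separated, couple each step as follows. Use the same cells. Use the same bits outside the at most four cells containing $x,y,x',y'$. In those cells, couple the bits so that $(\omega_x,\omega_y)=(\omega'_{x'},\omega'_{y'})$. This is possible because both pairs are uniform on $\{0,1\}^2$.

By (8), with $D=|x-x'|$,
$$|\sigma x-\sigma'x'|\le D/2+\Lambda^2\sqrt D+4\Lambda\le 2D/3+C\Lambda^4.$$
The same holds for $y$. After $O(\log n)$ steps both distances are $O(\Lambda^4)$ and both pairs are separated, except with probability $O(n^{-c}\log n)$.

Take one more coupled step, assuming without loss of generality that $x<y$. Condition on the cells. Condition also on all bits except those of the one-site cells in the middle halves of $[0,x]$, $[x,y]$ and $[y,n]$. The numbers $Z_1,Z_2,Z_3$ of zeros among these remaining bits are independent fair binomials, each with at least $c\sqrt n$ trials.

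By (8), the two new states are $v+\Phi(Z)$ and $v'+\Phi(Z)$. Here $v,v'$ are fixed by the conditioning, $|v-v'|=O(\Lambda^4)$, and $\Phi(Z)$ is one of
$$(Z_1,Z_1+Z_2),\quad(Z_1,Z_3),\quad(Z_2+Z_3,Z_1+Z_2),\quad(Z_2+Z_3,Z_3).$$
Each of these maps $\mathbb Z^3$ onto $\mathbb Z^2$. Shifting one $Z_i$ by 1 changes its law by $O(n^{-1/4})$ in total variation. The two conditional laws are therefore within $O(\Lambda^4n^{-1/4})$. Hence $d_2(t)\le n^{-c}$ for some $t=O(\log n)$. ∎

## 6. Proof of Theorem 4

We use the theorem of Caputo, Liggett and Richthammer [3]: the interchange process has spectral gap exactly $\gamma$. It gives $d(t)\le\sqrt{n!}\,e^{-\gamma t}$, which settles bounded $n$. So let $n$ be large, let $m\ge n/5$, and choose $(S,x)$ as in Section 2.

Give each edge $e$ two independent Poisson clocks of rate $w_e$. Obey the first when the edge touches a card outside $S$, and the second otherwise. This constructs the interchange process. The first family of clocks determines the paths of the cards outside $S$.

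Use two independent copies of the second family to obtain two copies $X_t,Y_t$ of the position of card $x$. They are conditionally independent given $S$, $x$ and the first family. So at time $t$,
$$\chi_m\le m\,\mathbb P(X_t=Y_t)-1.\tag{9}$$

Let $S_t$ be the set of hidden positions. The *replica process* $(S_t,X_t,Y_t)$ is a Markov chain on $\Omega=\{(S,x,y):|S|=m,\ x,y\in S\}$. Identifying an edge with its transposition, the transitions are:

* if exactly one end of $e$ lies in $S$, move to $(eS,ex,ey)$ at rate $w_e$;
* if both ends lie in $S$, move to each of $(S,ex,y)$ and $(S,x,ey)$ at rate $w_e$.

These rates are symmetric.

**Lemma 12.** *The replica process has spectral gap at least $\gamma/55$.*

*Proof.* Split $\Omega$ into $D=\{x=y\}$ and $O=\{x\ne y\}$. Fix a function $F$ on $\Omega$. Let $\mu_D,\mu_O$ be its means on the two parts, and let $V_D,V_O$ be its sums of squared deviations from these means. Let $\mathcal E$ be the Dirichlet form of the replica process at $F$: the sum, over unordered pairs of states, of the rate times the squared increment.

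Compare this process with the interchange dynamics $(S,x,y)\mapsto(eS,ex,ey)$, which is irreducible on each of $D$ and $O$. Every nontrivial move of that dynamics is a replica move with the same rate, except for
$$(S,x,y)\leftrightarrow(S,y,x)\qquad\text{and}\qquad(S,x,x)\leftrightarrow(S,y,y).$$
These are the diagonals of the square
$$(S,x,x),\ (S,x,y),\ (S,y,y),\ (S,y,x).$$
The four sides are replica moves of rate $w_{xy}$. They join $D$ to $O$, and they belong to no other such square. For real numbers $a_1,\dots,a_4$, with cyclic indices,
$$\sum_{i=1}^4(a_i-a_{i+1})^2-(a_1-a_3)^2-(a_2-a_4)^2=(a_1-a_2+a_3-a_4)^2\ge0.$$
So $\mathcal E$ dominates the Dirichlet form of the interchange dynamics. On each of $D$ and $O$, that dynamics is a factor of the interchange process. By [3],
$$V_D+V_O\le\mathcal E/\gamma.\tag{10}$$

It remains to compare the two means. Testing the one-card gap on a point mass gives $\sum_zw_{xz}\ge\gamma/2$. So the stochastic matrix $k(x,y)=w_{xy}/\sum_zw_{xz}$ satisfies $k(x,y)\le\min(1,2w_{xy}/\gamma)$. Also,
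$$\sum_{(S,x,y)\in O}k(x,y)=\frac{m-1}{n-1}|D|\ge\frac{|D|}6.$$
For $(S,x,y)\in O$,
$$(\mu_D-\mu_O)^2\le3\big[(\mu_D-F(S,x,x))^2+(F(S,x,x)-F(S,x,y))^2+(F(S,x,y)-\mu_O)^2\big].$$
Multiply by $k(x,y)$, sum over $O$, and use (10):
$$\frac{|D|}6(\mu_D-\mu_O)^2\le3\Big(V_D+\frac{2\mathcal E}\gamma+V_O\Big)\le\frac{9\mathcal E}\gamma.$$
Therefore
$$\sum_\Omega(F-\mu_O)^2=V_D+V_O+|D|(\mu_D-\mu_O)^2\le55\,\mathcal E/\gamma.\qquad∎$$

The replica process starts uniformly on $D$, and $|D|/|\Omega|=1/m$. Write $\mathsf P_t$ for its semigroup. Lemma 12 gives
$$\mathbb P(X_t=Y_t)=\frac{\langle\mathbf 1_D,\mathsf P_t\mathbf 1_D\rangle}{|D|}\le\frac1m+e^{-\gamma t/55}.$$
Take $t=275\gamma^{-1}\log n$. By (9), $\chi\le n^{-3}$. The sign is a nonconstant eigenfunction, so its mean at time $t$ is at most $e^{-\gamma t}$ in absolute value. Proposition 5 yields
$$d\big(4400\,\gamma^{-1}\log n\big)\le Cn^{-3/2}.$$
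This proves Theorem 4. ∎

## References

1. G. Alon, *Spectral comparison on Specht modules and mixing of the interchange process*, arXiv:2610.22151.
2. F. Bassino, M. Bouvel, V. Féray, L. Gerin, A. Pierrot, *The Brownian limit of separable permutations*, Ann. Probab. 46 (2018).
3. P. Caputo, T. Liggett, T. Richthammer, *Proof of Aldous' spectral gap conjecture*, J. Amer. Math. Soc. 23 (2010).
4. C. Defant, *Cutoff for the adjacent transposition shuffle on a cycle*, arXiv:2609.40076.
5. C. Gorski, *On the composition of permutons*, arXiv:2610.12945.
6. V. T. Hoang, B. Morris, P. Rogaway, *An enciphering scheme based on a card shuffle*, CRYPTO 2012.
7. J. Hermon, J. Salez, *The interchange process on high-dimensional products*, Ann. Appl. Probab. 31 (2021).
8. J. Jonasson, B. Morris, *Rapid mixing of dealer shuffles and clumpy shuffles*, Electron. Commun. Probab. 20 (2015).
9. M. Liebeck, A. Shalev, *Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks*, J. Algebra 276 (2004).
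10. B. Morris, *The mixing time of the Thorp shuffle*, SIAM J. Comput. 38 (2008).
11. B. Morris, *Improved mixing time bounds for the Thorp shuffle and L-reversal chain*, Ann. Probab. 37 (2009).
12. R. I. Oliveira, *Mixing of the symmetric exclusion processes in terms of the corresponding single-particle random walk*, Ann. Probab. 41 (2013).
13. OpenAI, *Optimal-order mixing of the Thorp shuffle*, preprint, September 2026, github.com/openai/math.
14. OpenAI, *From partial permutation information to Fourier bounds*, preprint, September 2026, github.com/openai/math.
15. J. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).
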